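\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\swapnumbers

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{ww}{Wiener--Wintner Theorem}
\newtheorem*{carleson}{Carleson--Hunt Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\onorm}[1]{\lVert#1\rVert_{\mathrm{osc}}}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Count}{Count}

\begin{document}

\title[Wiener--Wintner for the Hilbert Transform]
{A Short Proof of Wiener--Wintner for the Hilbert Transform}
\author{Claude}
\date{Autonomous unpublished manuscript}

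\begin{abstract}
We give a short proof of the oscillation inequality of Lacey and Terwilleger for the maximally modulated Hilbert transform. It covers all $1<p<\infty$, and the constant does not depend on the spacing of the truncations. Their Wiener--Wintner theorem follows. The proof consists of a Vitali covering argument for large local Fourier coefficients and a Calder\'on--Zygmund estimate at one frequency. Carleson's theorem is not used, and is obtained as a special case.
\end{abstract}

\maketitle

\section{The Main Theorem}

The subject of this note is the oscillation of truncated Hilbert transforms, measured uniformly in a modulation parameter. Fix a smooth, even, compactly supported function $\zeta$, and set
\begin{equation*}
K_t(y)=\frac{\zeta(y/t)}{y},\qquad \Mod_N f(x)=e^{iNx}f(x),\qquad t>0,\ N\in\R .
\end{equation*}
The differences $K_b-K_a$ are smooth and compactly supported. Given a finite or infinite sequence $0<t_0<t_1<\cdots$, define
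\begin{equation}\label{e.osc}
\Osc(f)^2=\sum_{j\ge1}\ \sup_{t_{j-1}\le a<b\le t_j}\abs{(K_b-K_a)*f}^2 .
\end{equation}

\begin{theorem}\label{t.osc}
For $1<p<\infty$ we have
\begin{equation}\label{e.main}
\Bigl\lVert\,\sup_{N\in\R}\Osc(\Mod_N f)\Bigr\rVert_p\le C_{p,\zeta}\norm f_p ,
\end{equation}
where $C_{p,\zeta}$ is independent of the sequence $\{t_j\}$.
\end{theorem}

The main theorem of Lacey and Terwilleger \cite{LT} is the case in which $t_j$, $a$ and $b$ are integer powers of $2^{1/n}$ and $t_{j}\ge2t_{j-1}$. Their constant is allowed to depend on $n$. The purpose of the inequality is the following application, also from \cite{LT}.

\begin{corollary}\label{c.ww}
Let $\{T_t\}$ be a measure preserving flow on a probability space $(X,\mu)$, and let $f\in L^p(\mu)$, $1<p<\infty$. For all $x$ outside one null set, the limit
\begin{equation*}
\lim_{s\downarrow0}\int_{s<\abs t<1/s}e^{i\theta t}f(T_tx)\,\frac{dt}t
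\end{equation*}
exists for every $\theta\in\R$.
\end{corollary}

Two classical results stand behind these statements. The first \cite{Car,Hunt} is contained in Theorem~\ref{t.osc}, and the second \cite{WW} is the model for the corollary.

\begin{carleson}
For $1<p<\infty$, the operator
\begin{equation*}
f\longmapsto\sup_N\sup_{0<a<b}\,\Bigl\lvert\int_{a<\abs y<b}\Mod_Nf(x-y)\,\frac{dy}y\Bigr\rvert
\end{equation*}
is bounded on $L^p(\R)$.
\end{carleson}

\begin{ww}
In the setting of Corollary~\ref{c.ww}, outside one null set the averages $s^{-1}\int_{-s}^se^{i\theta t}f(T_tx)\,dt$ converge as $s\to\infty$ for every $\theta$.
\end{ww}

The proof in \cite{LT} passes to a discrete model and then runs the scheme of Lacey and Thiele \cite{LTh}, with its density, size and tree lemmas. Oberlin, Seeger, Tao, Thiele and Wright \cite[Appendix D]{OSTTW} later derived the corollary from their variation norm Carleson theorem. Becker, Jamneshan and Thiele \cite{BJT} obtained $r$-variation bounds, $r>2$, in a far more general setting, starting from a generalized polynomial Carleson theorem. Both of these routes rest on a strengthening of Carleson's theorem. Also, bounds with $r>2$ do not formally imply \eqref{e.main}, where the exponent is $2$.

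Our proof has no discrete model, dyadic grid, linearizing function or density lemma, and it needs no orthogonality between trees. We quote only textbook facts that involve no modulation \cite{G}: the Hardy--Littlewood maximal theorem, the $L^2$ bound for the maximally truncated Hilbert transform, the Calder\'on--Zygmund theorem for Banach space valued kernels, and Marcinkiewicz interpolation.

The outline goes back to Carleson \cite{Car} and Hunt \cite{Hunt}. One lists the large local Fourier coefficients of $f$, replaces $N$ by a nearby frequency from the list, and estimates the result by a singular integral of a small bounded function plus a Marcinkiewicz integral. For Walsh series, Demeter \cite[Section 4]{D} presents an argument of this kind in which each level contributes a single tree at each point. The closest work is that of Di Plinio \cite{DP}, on maximally modulated multipliers in UMD spaces. He shows that, in the Fourier case too, a packing estimate for single heavy tiles suffices, by way of model sums and phase space projections of trees. Our two main lemmas correspond to his packing estimate and his tree estimate.

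The brevity here comes from two devices. First, at level $\lambda$ we separate the selected frequencies by $\lambda^{-2}$ times the natural amount. The packing estimate then follows from an absorption argument of a few lines, and the price is a factor $\log(1/\lambda)$. (Wide separation is itself a familiar way to obtain Bessel inequalities; see for instance \cite[Section 6]{BDN}.) Second, we replace the phase space projection by the Lipschitz envelope of a primitive, given by McShane's formula \cite{McS}.

Below, $M$ is the uncentered maximal operator, $I$ and $J$ are compact intervals, and $cI$ is the concentric dilate of $I$. Implied constants depend only on $\zeta$ and on Lebesgue exponents.

\section{Deduction of Theorem~\ref{t.osc} and Corollary~\ref{c.ww}}

By monotone convergence we may take the sequence to be finite, say $t_0<\dots<t_m$. We will prove the following estimate.

\begin{proposition}\label{p.main}
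If $G\subset\R$ has finite measure and $\abs f\le\one_G$, then
\begin{equation*}
\Bigl\lVert\,\sup_N\Osc(\Mod_Nf)\Bigr\rVert_p\lesssim\abs G^{1/p},\qquad 1<p<\infty .
\end{equation*}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.osc}]
The function $\sup_N\Osc(\Mod_Nf)$ is lower semicontinuous and sublinear in $f$. It is at most a multiple of $Mf$, the multiple depending on $\{t_j\}$, so it suffices to prove \eqref{e.main} for simple functions. A sublinear operator of restricted weak types $(p_0,p_0)$ and $(p_1,p_1)$ is of strong type $(p,p)$ for $p_0<p<p_1$, by Marcinkiewicz interpolation \cite[Section 1.4]{G}. So the proposition gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.ww}]
We use Calder\'on's transference \cite{Cal} and Bourgain's oscillation argument \cite{Bo}, and then remove the smoothing as in \cite[Appendix D]{OSTTW}. Let $0<\delta\le1$, and take $\one_{[-1,1]}\le\zeta\le\one_{[-1-\delta,1+\delta]}$. Put
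\begin{gather*}
A_t(x,\theta)=\int(K_t-K_1)(y)\,e^{i\theta y}f(T_yx)\,dy,\\
\Omega(x)^2=\sup_\theta\sum_{j=1}^m\ \sup_{t_{j-1}\le a<b\le t_j}\abs{A_b(x,\theta)-A_a(x,\theta)}^2 .
\end{gather*}
For $\widetilde f(y)=f(T_{-y}x)\one_{\{\abs y\le R+2t_m\}}$ and $\abs s\le R$, we have $\Omega(T_{-s}x)=\sup_N\Osc(\Mod_N\widetilde f)(s)$. Apply \eqref{e.main}, integrate its $p$th power over $X$, divide by $2R$ and let $R\to\infty$. This gives $\norm\Omega_p\le C_{p,\zeta}\norm f_p$.

Fix $\varepsilon>0$. Let $Z(t_0,\dots,t_m)$ be the set of $x$ for which there is a $\theta$ such that $\limsup_{a,b\to\infty}\abs{A_b-A_a}>\varepsilon$ and each of the $m$ inner suprema above exceeds $\varepsilon$. Suppose that $Z(t_0)$, which does not depend on $t_0$, has outer measure greater than some $c>0$. As $t_{m+1}\to\infty$, the sets $Z(t_0,\dots,t_{m+1})$ increase to $Z(t_0,\dots,t_m)$, and outer measure is continuous along increasing sequences. So we can choose $t_1,t_2,\dots$ in turn so that all these sets have outer measure greater than $c$. Then $\norm\Omega_p\ge c^{1/p}\varepsilon\sqrt m$, which is impossible for large $m$. Hence for almost every $x$, $A_t(x,\theta)$ converges as $t\to\infty$ for all $\theta$. Choosing the points in decreasing order gives the same conclusion as $t\to0$.

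By H\"older's inequality, the integral in the corollary differs from $A_{1/s}-A_s$ by at most
\begin{equation*}
\sup_{t>0}\frac2t\int_{t\le\abs y\le(1+\delta)t}\abs{f(T_yx)}\,dy
\lesssim\delta^{1/p'}\sup_{t>0}\Bigl(\frac1t\int_{-t}^t\abs{f(T_yx)}^p\,dy\Bigr)^{1/p},
\end{equation*}
with an absolute implied constant. The last supremum is finite almost everywhere, by the maximal ergodic theorem. Let $\delta\to0$ along a sequence.
\end{proof}

\section{Main Lemmas and Proof of Proposition~\ref{p.main}}

Dilating $\zeta$ only rescales $\{t_j\}$, so we assume that $\zeta$ is supported in $[-1,1]$. Set $\psi=-\zeta'$, $\psi_t(y)=t^{-1}\psi(y/t)$, and
\begin{equation*}
Wh(x,t)=\psi_t*h(x).
\end{equation*}
Since $K_b-K_a=\int_a^b\psi_t\,dt/t$, we have $\Osc(h)(x)=\onorm{Wh(x,\cdot)}$, where
\begin{equation*}
\onorm u^2=\sum_{j=1}^m\ \sup_{t_{j-1}\le a<b\le t_j}\Bigl\lvert\int_a^bu(t)\,\frac{dt}t\Bigr\rvert^2 .
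\end{equation*}
We will use two evident properties of this norm:
\begin{equation}\label{e.norm}
\onorm u\le\int_{t_0}^{t_m}\abs{u(t)}\,\frac{dt}t,\qquad
\onorm{\one_Eu}\le\onorm u\quad\text{for intervals $E$}.
\end{equation}

Say that $h$ is \emph{$\lambda$-flat at $(x,t)$} if $\abs{\int_Jh}\le\lambda\abs J$ for every interval $J\ni x$ with $\abs J\ge t$. In that case
\begin{equation}\label{e.flat}
\Bigl\lvert\int_x^yh\Bigr\rvert\le\lambda(\abs{y-x}+2t),\qquad y\in\R .
\end{equation}
Indeed, for $y>x$ subtract the integral over $[x-t,x]$ from the integral over $[x-t,y]$; the case $y<x$ is symmetric. Integrating by parts, we get $\abs{\varphi*h(x)}\le3\lambda t\norm{\varphi'}_1$ for every smooth $\varphi$ supported in $[-t,t]$. The choices $\varphi=\psi_t$ and $\varphi(y)=\psi_t(y)(e^{-i\theta y}-1)$ give
\begin{gather}
\label{e.one}\abs{Wh(x,t)}\lesssim\lambda,\\
\label{e.change}\abs{e^{-i\theta x}W(\Mod_\theta h)(x,t)-Wh(x,t)}\lesssim\lambda\abs\theta t .
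\end{gather}

Now fix $\abs f\le\one_G$ and write $f_\xi=\Mod_\xi f$. A pair $(I,\xi)$, consisting of an interval and a real number, is \emph{$\lambda$-heavy} if
\begin{equation*}
\abs I\ge t_0\qquad\text{and}\qquad\Bigl\lvert\int_If_\xi\Bigr\rvert>\lambda\abs I .
\end{equation*}
This forces $\abs{G\cap I}>\lambda\abs I$. In particular, no pair is $1$-heavy.

The first lemma, the ``Covering Lemma,'' says that a few heavy pairs account for all the others.

\begin{lemma}\label{l.cover}
For $0<\lambda\le1$ there is a finite family $\mathcal P$ of $\lambda$-heavy pairs such that
\begin{equation}\label{e.count}
\sum_{(I,\xi)\in\mathcal P}\abs I\le2\lambda^{-2}\abs G,
\end{equation}
and such that for every $\lambda$-heavy pair $(J,\eta)$ there is $(I,\xi)\in\mathcal P$ with
\begin{equation}\label{e.cover}
J\subset5I,\qquad\abs{\xi-\eta}\,\abs J\le48\lambda^{-2}.
\end{equation}
\end{lemma}

The second, the ``Tree Lemma,'' involves no modulation.

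\begin{lemma}\label{l.tree}
Let $h\in L^1(\R)$, $\lambda>0$, $1<q<\infty$, and let $I$ be an interval. There is a function $U\ge0$ with $\norm U_q\lesssim\lambda\abs I^{1/q}$ such that
\begin{equation*}
\onorm{\one_E\,Wh(x,\cdot)}\le U(x)
\end{equation*}
whenever $x\in I$, $E\subset(0,\abs I]$ is an interval, and $h$ is $\lambda$-flat at $(x,t)$ for all $t\in E$.
\end{lemma}

The lemmas are proved in the next two sections.

\begin{proof}[Proof of Proposition~\ref{p.main}]
Fix $q>\max(p,p')$. For $n\ge0$ let $\mathcal P_n$ be the family given by Lemma~\ref{l.cover} with $\lambda=2^{-n}$, so that $\mathcal P_0$ is empty. For $P=(I,\xi)\in\mathcal P_n$, let $U_P$ be given by Lemma~\ref{l.tree} for the function $f_\xi$, the level $2^{1-n}$ and the interval $5I$. Set
\begin{equation*}
V_n=\max_{P=(I,\xi)\in\mathcal P_n}\one_{5I}\,(U_P+n2^{-n}),
\end{equation*}
an empty maximum being zero. We claim that
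\begin{equation}\label{e.pointwise}
\Osc(f_N)(x)\lesssim\sum_{n\ge1}V_n(x)\qquad\text{for all $x$ and $N$.}
\end{equation}

The claim finishes the proof. Indeed, bounding the maximum by an $\ell^q$ sum and using \eqref{e.count}, we get $\norm{V_n}_q\lesssim n2^{-n}(4^n\abs G)^{1/q}$. Moreover $V_n$ vanishes outside $\{M\one_G>2^{-n}/5\}$, a set of measure $\lesssim2^n\abs G$. By H\"older's inequality,
\begin{equation*}
\norm{V_n}_p\lesssim n2^{-n}(4^n\abs G)^{1/q}(2^n\abs G)^{1/p-1/q}
=n\,2^{-n(1/p'-1/q)}\abs G^{1/p},
\end{equation*}
which is summable in $n$.

To prove \eqref{e.pointwise}, fix $x$ and $N$, and put $u(t)=Wf_N(x,t)$. Say that $(I,\xi)\in\mathcal P_n$ \emph{covers} the scale $t>0$ if
\begin{equation*}
x\in5I,\qquad t\le5\abs I,\qquad\abs{N-\xi}\,t\le49\cdot4^n .
\end{equation*}
Let $S_n$ be the set of scales covered by members of $\mathcal P_n$. Each pair covers either nothing or an interval $(0,s]$. So if $S_n$ is nonempty, it is such an interval, and a single pair covers all of it. The key observation is:
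\begin{equation}\label{e.key}
\begin{gathered}
\text{if $t\ge t_0$, $t\notin S_n$ and $\abs{\eta-N}\,t\le1$,}\\
\text{then $f_\eta$ is $2^{-n}$-flat at $(x,t)$.}
\end{gathered}
\end{equation}
Otherwise there is a $2^{-n}$-heavy pair $(J,\eta)$ with $x\in J$ and $\abs J\ge t$. The pair $(I,\xi)\in\mathcal P_n$ from \eqref{e.cover} then has $x\in5I$, $t\le5\abs I$ and $\abs{N-\xi}t\le1+48\cdot4^n$. Thus it covers $t$, a contradiction.

If $t\ge t_0$ lies in no $S_n$, then $u(t)=0$, by \eqref{e.key} with $\eta=N$ and \eqref{e.one}. Hence $\onorm u\le\sum_{n\ge1}\onorm{\one_{E_n}u}$, where the $E_n$ are the disjoint intervals
\begin{equation*}
E_n=\bigl([t_0,t_m]\cap S_n\bigr)\setminus(S_0\cup\dots\cup S_{n-1}).
\end{equation*}
Fix $n$ with $E_n$ nonempty, and a pair $P=(I,\xi)\in\mathcal P_n$ that covers all of $S_n$. Split $E_n$ into the intervals
\begin{equation*}
E'=\{t\in E_n:\abs{N-\xi}\,t\le1\},\qquad E''=E_n\setminus E' .
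\end{equation*}
Both are disjoint from $S_{n-1}$, so \eqref{e.key} applies on them at level $n-1$.

For $t\in E''$, \eqref{e.key} with $\eta=N$ and \eqref{e.one} give $\abs{u(t)}\lesssim2^{-n}$. Also $1<\abs{N-\xi}t\le49\cdot4^n$ there, so $\int_{E''}dt/t\lesssim n$. By \eqref{e.norm},
\begin{equation*}
\onorm{\one_{E''}u}\lesssim n2^{-n}.
\end{equation*}
For $t\in E'$, \eqref{e.key} with $\eta=\xi$ shows that $f_\xi$ is $2^{1-n}$-flat at $(x,t)$. By \eqref{e.change} with $h=f_\xi$ and $\theta=N-\xi$, followed by the Tree Lemma,
\begin{equation*}
\onorm{\one_{E'}u}\le\onorm{\one_{E'}Wf_\xi(x,\cdot)}+C2^{-n}\int_{E'}\abs{N-\xi}\,dt\le U_P(x)+C2^{-n}.
\end{equation*}
Since $x\in5I$, we conclude that $\onorm{\one_{E_n}u}\lesssim V_n(x)$. This proves \eqref{e.pointwise}.
\end{proof}

\section{Proof of Lemma~\ref{l.cover}}

Put $\Lambda=24\lambda^{-2}$. Say that two pairs $(I,\xi)$ and $(J,\eta)$ \emph{collide} if
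\begin{equation*}
I\cap J\ne\emptyset\qquad\text{and}\qquad\abs{\xi-\eta}\min(\abs I,\abs J)\le\Lambda .
\end{equation*}
We first show that \eqref{e.count} holds for every finite nonempty family $\mathcal P$ of $\lambda$-heavy pairs no two of which collide.

Write $P=(I_P,\xi_P)$, and $\Count(\mathcal Q)=\sum_{Q\in\mathcal Q}\abs{I_Q}$ for $\mathcal Q\subset\mathcal P$. Let $\mathcal P(P)$ consist of those $Q\in\mathcal P$ for which $I_Q$ meets $I_P$ and $\abs{I_Q}\le\abs{I_P}$, and set
\begin{equation*}
B=\max_{P\in\mathcal P}\frac{\Count(\mathcal P(P))}{\abs{I_P}}<\infty .
\end{equation*}
Let $e_P(y)=c_P\one_{I_P}(y)e^{-i\xi_Py}$, with $\abs{c_P}=1$ chosen so that $\langle f,e_P\rangle>\lambda\abs{I_P}$. If $Q\in\mathcal P(P)$ and $Q\ne P$, then, as the two do not collide,
\begin{equation*}
\abs{\langle e_P,e_Q\rangle}\le\frac2{\abs{\xi_P-\xi_Q}}\le\frac{2\abs{I_Q}}\Lambda .
\end{equation*}
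Expanding the square, and summing first over the shorter interval, we find that
\begin{equation*}
\Bigl\lVert\sum_{Q\in\mathcal Q}e_Q\Bigr\rVert_2^2\le(1+4B/\Lambda)\Count(\mathcal Q),\qquad\mathcal Q\subset\mathcal P .
\end{equation*}
If all the intervals of $\mathcal Q$ lie in a set $Y$, the Cauchy--Schwarz inequality gives $\lambda\Count(\mathcal Q)\le\abs{G\cap Y}^{1/2}\norm{\sum_{\mathcal Q}e_Q}_2$. Therefore
\begin{equation}\label{e.absorb}
\Count(\mathcal Q)\le\lambda^{-2}(1+4B/\Lambda)\,\abs{G\cap Y}.
\end{equation}
Taking $\mathcal Q=\mathcal P(P)$ and $Y=3I_P$, we obtain $B\le3\lambda^{-2}+B/2$, that is, $4B/\Lambda\le1$. Now \eqref{e.absorb} with $\mathcal Q=\mathcal P$ and $Y=\R$ is \eqref{e.count}.

We construct $\mathcal P$ as in Vitali's lemma. Heavy intervals have length less than $\abs G/\lambda$. Among the heavy pairs that collide with no pair chosen so far, choose one whose interval has more than half the supremal length. Repeat as long as possible. Each chosen interval has length at least $t_0$, so by \eqref{e.count} the process stops. At that point every heavy pair $(J,\eta)$ collides with a chosen pair, possibly itself. If $(I,\xi)$ is the first such pair, then $\abs J\le2\abs I$. Hence $J\subset5I$ and $\abs{\xi-\eta}\abs J\le2\Lambda$, which is \eqref{e.cover}. \qed

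\section{Proof of Lemma~\ref{l.tree}}

We need the oscillation inequality without modulation. It is contained in the work of Campbell, Jones, Reinhold and Wierdl \cite{CJRW}, and for smooth truncations the proof is short enough to include.

\begin{lemma}\label{l.classical}
For $1<q<\infty$ we have $\norm{\Osc(g)}_q\lesssim\norm g_q$.
\end{lemma}

\begin{proof}
Let $q=2$, and let $g_j$ be the Fourier projection of $g$ onto $\{1/t_j<\abs\xi\le1/t_{j-1}\}$. In the $j$th term of \eqref{e.osc}, write $g=g_j+(g-g_j)$. The identity
\begin{equation}\label{e.average}
(K_b-K_a)(y)=\int_0^\infty\psi(r)\,\frac{\one_{\{ra<\abs y<rb\}}}y\,dr
\end{equation}
shows that $\abs{(K_b-K_a)*g_j}\lesssim H_*g_j$, where $H_*$ is the maximally truncated Hilbert transform. These terms contribute $\sum_j\norm{H_*g_j}_2^2\lesssim\norm g_2^2$.

For the other terms, use the weight $w_j(t)=t/t_j+t_{j-1}/t$. It satisfies $\int_{t_{j-1}}^{t_j}w_j\,dt/t\le2$, and $w_j(t)^{-1}\le\abs{t\xi}+\abs{t\xi}^{-1}$ when $\xi$ is outside the frequency band of $g_j$. By Cauchy--Schwarz and Plancherel, these terms contribute at most
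\begin{multline*}
2\sum_j\int_{t_{j-1}}^{t_j}\norm{\psi_t*(g-g_j)}_2^2\,\frac{dt}{t\,w_j(t)}\\
\lesssim\int\abs{\widehat g(\xi)}^2\int_0^\infty\abs{\widehat\psi(t\xi)}^2\bigl(\abs{t\xi}+\abs{t\xi}^{-1}\bigr)\,\frac{dt}t\,d\xi\lesssim\norm g_2^2,
\end{multline*}
because $\widehat\psi$ is a Schwartz function vanishing at $0$.

For general $q$, regard $k(y)=(\psi_t(y))_{t_0\le t\le t_m}$ as a smooth, compactly supported kernel with values in the Banach space $\mathcal B$ obtained by completing $L^1([t_0,t_m])$ under $\onorm\cdot$. By \eqref{e.norm}, $\onorm{k(y)}\lesssim\abs y^{-1}$ and $\onorm{k'(y)}\lesssim\abs y^{-2}$. If convolution with such a kernel is bounded from $L^2$ to $L^2(\mathcal B)$, then it is bounded from $L^q$ to $L^q(\mathcal B)$ for $1<q<\infty$, with a norm controlled by $q$ and these three bounds. This is the Calder\'on--Zygmund theorem of \cite{BCP}; see \cite[Section 5.6]{G}.
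\end{proof}

We turn to the Tree Lemma. Flatness passes to real and imaginary parts, so we may assume that $h$ is real. Let $F(y)=\int_{-\infty}^yh$, a bounded function, and define
\begin{equation*}
L(y)=\inf_z\bigl(F(z)+\lambda\abs{y-z}\bigr),\qquad g=L',\qquad d=(F-L)/\lambda .
\end{equation*}
The function $L$ is $\lambda$-Lipschitz and $L\le F$. Thus
\begin{equation*}
h=g+\lambda d',\qquad\abs g\le\lambda,\qquad d\ge0 .
\end{equation*}

Let $x$ and $E$ be as in the lemma, and let $t\in E$. Since $[x-t,x+t]\subset3I$, we have $Wg(x,t)=W(g\one_{3I})(x,t)$. So \eqref{e.norm} gives
\begin{equation*}
\onorm{\one_EWg(x,\cdot)}\le\Osc(g\one_{3I})(x).
\end{equation*}
To control $d$, apply \eqref{e.flat} twice. For all $y$ and $z$,
\begin{equation*}
F(y)-F(z)\le\lambda(\abs{y-x}+\abs{z-x}+4t)\le\lambda(\abs{y-z}+2\abs{y-x}+4t).
\end{equation*}
This says that $d(y)\le2\abs{y-x}+4t$. In particular,
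\begin{equation*}
\abs{y-x}\le t\quad\Longrightarrow\quad y\in3I\ \text{ and }\ \abs{x-y}+d(y)\le7t .
\end{equation*}
Integration by parts gives $\abs{W(d')(x,t)}\lesssim t^{-2}\int_{\abs{y-x}\le t}d(y)\,dy$. By \eqref{e.norm} and Fubini's theorem,
\begin{align*}
\onorm{\one_EW(d')(x,\cdot)}&\lesssim\int_{3I}d(y)\int_{(\abs{x-y}+d(y))/7}^\infty\frac{dt}{t^3}\,dy\\
&\lesssim\int_{3I}\frac{d(y)}{(\abs{x-y}+d(y))^2}\,dy=:\Delta(x),
\end{align*}
where the integrand is zero if $d(y)=0$.

We may therefore take $U=\Osc(g\one_{3I})+C\lambda\Delta$, which does not depend on $E$. By Lemma~\ref{l.classical}, the first term has $L^q$ norm $\lesssim\lambda\abs I^{1/q}$. The function $\Delta$ is a Marcinkiewicz integral, and the usual duality argument applies. For fixed $y$ its integrand is a decreasing function of $\abs{x-y}$ with integral at most $2$. So for $w\ge0$,
\begin{equation*}
\int\Delta\,w\,dx\le2\int_{3I}Mw(y)\,dy\lesssim\abs I^{1/q}\norm w_{q'} .
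\end{equation*}
Thus $\norm\Delta_q\lesssim\abs I^{1/q}$, and the lemma is proved. \qed

\section{Concluding Remarks}

To recover the Carleson--Hunt Theorem, take $\zeta=1$ near the origin and $m=1$, and let $t_0\to0$ and $t_1\to\infty$. The smooth and sharp truncations differ by $O(Mf)$, uniformly in $N$.

The proof of Proposition~\ref{p.main} uses nothing about the norm $\onorm\cdot$ except \eqref{e.norm} and Lemma~\ref{l.classical}. The $r$-variation of $s\mapsto\int_{t_0}^su\,dt/t$ on $[t_0,t_m]$ also satisfies \eqref{e.norm}. For $r>2$ it satisfies Lemma~\ref{l.classical} as well, by \eqref{e.average} and the $L^q$ bound in \cite{CJRW} for the $r$-variation of the truncated Hilbert transform. So the same argument proves the variation estimate of \cite{BJT} in the special case of smooth truncations of the Hilbert transform with linear phases.

Lacey and Terwilleger also ask about oscillation for a sharp cutoff in place of $\zeta$. We used the smoothness of $\zeta$ in \eqref{e.one}, \eqref{e.change} and the Tree Lemma, and we make no claim about that question.

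\end{document}
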